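# Weak-coupling perturbation theory for lattice Yang–Mills theory is asymptotic in infinite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Wilson's lattice gauge theory with a compact Lie gauge group in dimension $d\ge4$, we prove that infinite-volume expectations of local observables have asymptotic expansions to all orders in $1/\beta$. For $SU(N)$, the coefficients are the termwise limits of finite-volume perturbation theory with twisted boundary conditions. For semisimple groups in $d=3$, the expansion holds with error $O(\beta^{-4+\varepsilon})$. We also show that the mass gap is $O(\beta^{-1+\varepsilon})$ for $d=3$, and smaller than every power of $1/\beta$ for $d\ge4$.

## 1. Introduction

Let $G\subset U(N)$ be a closed subgroup of positive dimension with Lie algebra $\mathfrak g$, and let $d\ge3$. With the Hilbert–Schmidt norm, the Wilson action is
$$S(U)=\sum_p\operatorname{Re}\operatorname{tr}(1-U_p)=\tfrac12\sum_p|1-U_p|^2 .$$
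Let $\mathcal G_\beta$ be the set of infinite-volume limit points of the probability measures proportional to $e^{-\beta S}\,dU$ on periodic tori of even side. An *observable* is a smooth, real, gauge-invariant function of finitely many edges.

In a fixed finite volume, perturbation theory is Laplace's method, but its error bounds diverge with the volume. Patrascioiu and Seiler [PS] stressed that for non-Abelian groups "it is mathematically unknown if the PT expansion of a short distance quantity, such as the plaquette energy, remains valid as $L\to\infty$". They argued that it should not be trusted. We prove that it remains valid.

**Theorem 1.** Let $O$ be an observable.

(a) If $d\ge4$, there are numbers $a_m(O)$ such that for every $M$, as $\beta\to\infty$,
$$\sup_{\mathbb P\in\mathcal G_\beta}\Big|\mathbb E\,O-\sum_{m=0}^Ma_m(O)\beta^{-m}\Big|=O(\beta^{-M-1}).$$

(b) If $d=3$ and $G$ is semisimple, the same holds for $M=3$ with error $O(\beta^{-4+\varepsilon})$, for every $\varepsilon>0$.

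The exponent in (b) should be optimal, since a term $\beta^{-4}\log\beta$ is predicted for the plaquette [HK].

To identify the coefficients, take $G=SU(N)$. Choose $\Gamma_\mu\in G$ with $\Gamma_1\Gamma_2=e^{2\pi i/N}\Gamma_2\Gamma_1$ and $\Gamma_\mu=1$ for $\mu\ge3$. 't Hooft's twisted torus consists of the configurations with $U_{e+L\hat\mu}=\Gamma_\mu U_e\Gamma_\mu^{-1}$. It is a standard setting for lattice perturbation theory [BBP]. For fixed $L$, Laplace's method gives an expansion $\sum_m a_m^{(L)}(O)\beta^{-m}$ of the expectation of $O$.

**Theorem 2.** Let $G=SU(N)$ and let $L\to\infty$ through powers of $3$. Then $a_m^{(L)}(O)-a_m(O)$ is $O(L^{-4}\log^CL)$ for $d\ge4$ and every $m$. It is $O(L^{m-4}\log^CL)$ for $d=3$ and $m\le3$. Here $C$ depends on $m$.

Let $\operatorname{gap}(\mathbb P)$ be the supremum of all $\mathsf m\ge0$ such that $\operatorname{Cov}(f,\tau_xg)=O(e^{-\mathsf m|x|})$ for all observables $f,g$, where $\tau_x$ is translation.

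**Theorem 3.** We have $\sup_{\mathbb P\in\mathcal G_\beta}\operatorname{gap}(\mathbb P)=O(\beta^{-k})$ for every $k$ if $d\ge4$, and for every $k<1$ if $d=3$.

For $SU(N)$ in $d=3$, the conjectured gap is of order $1/\beta$. Divergence of the correlation length is the second half of Problem 5.1 in [C2]. We do not prove that the gap is positive, and we treat only states in $\mathcal G_\beta$.

**Previous results.** Chatterjee [C1] determined the $U(N)$ free energy up to $o(1)$. By convexity this gives $a_1$ for the plaquette. I know of no earlier result that gives even $a_2$ in infinite volume for a non-Abelian Lie group with $d\ge3$.

All-order expansions were known for Abelian models [BF] and for $O(N)$ spin models in $d\ge3$ [GO]. Those proofs rest on correlation inequalities or infrared bounds, which are not available here. Bałaban's ultraviolet stability theorems [B2] concern finite physical volume. For $G=U(1)$, much more than Theorem 3 is known; see for example [FS].

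In October 2026 OpenAI announced a construction of the four-dimensional continuum theory, which I know only through the accounts in [BC, DST]. It may overlap with the case $d=4$ of Theorem 3, so I claim no priority for that case. Nothing from it is used here.

**Method.** The key idea of [C1] is that an entropy bound makes plaquettes small, and axial gauge then makes all links small in a box of side $\beta^c$. In that box the theory is close to lattice Maxwell theory. We apply this idea to block-averaged fields at every scale up to $\beta^k$. Two further ingredients replace the usual large-field analysis.

1. We follow the gradient of the effective action in $L^1$. It evolves by conditional expectation, so errors grow by only a constant factor per scale (§5).
2. The resulting approximate Maxwell equation controls the curvature except for its slowly varying part. Reflection positivity controls that part, because $F_{\mu\nu}$ is odd under reflection of $x_\mu$ (§6).

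Our block average is a variant of Bałaban's [B1]. The formal integration in §4 is the homological form of the Feynman expansion [GJ], and the inductive power counting is in the spirit of [P].

## 2. Block fields and forces

On $\mathbb Z^d$, $|x|$ is the sup norm and $\langle x\rangle=1+|x|$. Edges and plaquettes are located at their lowest vertex. We write $\mathrm d$ for the lattice exterior derivative, and $\operatorname{poly}(j)$ for any bound $C(1+j)^C$.

Fix a smooth conjugation-equivariant map $\lg:G\to\mathfrak g$ that equals $\log$ near $1$ and satisfies $\lg g^{-1}=-\lg g$. Put $\kappa=1/3$ if $d=3$ and $\kappa=1$ otherwise, and set
$$\hbar_j=3^{(4-d)j}/\beta,\qquad\gamma_j=\kappa^{-j}/\beta .$$
The ratio $\hbar_j/\gamma_j\le1$ does not depend on $\beta$.

### 2.1 Basic facts

*Axial gauge.* Let $g_y$ be the holonomy along the comb path from $x$ to $y$, which adjusts the coordinates in the order $1,\dots,d$. Put $(\operatorname{ax}_xU)(y,y')=g_yU(y,y')g_{y'}^{-1}$. The proof of [C1, Lemma 10.2] gives
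$$|1-(\operatorname{ax}_xU)_e|\le\sum_p|1-U_p| ,\tag{1}$$
where the sum is over at most $C\langle e-x\rangle$ plaquettes within distance $\langle e-x\rangle$ of $x$. We also write $\operatorname{ax}_x$ for the induced map on $A=\log U$. Its linear part is a projection $\pi_xA=A-\mathrm d\lambda$, and $(\pi_xA)_e$ is a signed sum of $\mathrm dA$ over the same plaquettes.

*Reflection positivity.* Every $\mathbb P\in\mathcal G_\beta$ is invariant under translations and under the reflections $\sigma:x_\mu\mapsto-x_\mu$. For every real continuous local function $f$ of the edges in $\{x_\mu\ge0\}$, gauge invariant or not,
$$\mathbb E[f\cdot\sigma f]\ge0.\tag{2}$$
Indeed, the two halves of an even torus are conditionally independent mirror copies given the edges in the two reflection planes.

*Small plaquettes.* On a torus of side $L$, restricting all links to $|1-U_e|\le\beta^{-1/2}$ shows that the partition function is at least $\beta^{-CL^d}$ for $\beta\ge2$, as in [C1, Theorem 7.1]. The chessboard estimate [FILS] bounds the probability of an event in a unit cube by the $L^d$-th root of the probability that all its reflected copies occur. If every unit cube contains a plaquette with $|1-U_p|>t$, then $S\ge2^{1-d}L^dt^2$. Hence
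$$\mathbb P(|1-U_p|>t)\le\beta^Ce^{-2^{1-d}\beta t^2}.\tag{3}$$

### 2.2 The block map

For $\ell=3^j$ define
$$(Q_\ell A)_\mu(y)=\ell^{-d}\sum_{|x|<\ell/2}\ \sum_{t=0}^{\ell-1}A_\mu(\ell y+x+t\hat\mu).$$
With $Q=Q_3$ we have $Q_\ell=Q^j$.

Partition $\mathbb Z^d$ into blocks $\square_y=3y+\{-1,0,1\}^d$. For $x\in\square_y$, let $t_x$ be the comb holonomy from $3y$ to $x$. Then $\tilde U(x,x')=t_xU(x,x')t_{x'}^{-1}$ equals $1$ on a spanning tree of each block.

For a coarse edge $b=(y,y')$, let $W_b$ be the value of $\tilde U$ on the central edge joining $\square_y$ to $\square_{y'}$. This is the straight holonomy from $3y$ to $3y'$. Put $Z_e=\tilde U_e$ for $e$ inside a block, and $Z_e=\tilde U_eW_b^{-1}$ for $e$ joining $\square_y$ to $\square_{y'}$. Edges that are neither tree edges nor central edges are *fluctuation edges*. On all other edges $Z_e=1$.

Define
$$V_b=e^{X^-}e^{X^0}\,W_b\,e^{X^+}.$$
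Here $X^-,X^0,X^+$ are the sums of $Q(b,e)\lg Z_e$ over the edges inside $\square_y$, between the two blocks, and inside $\square_{y'}$, respectively. The construction has three properties.

* The change of variables $U\mapsto(t,Z,V)$ is smooth and of finite range in both directions. It preserves product Haar measure, because each stage multiplies variables by functions of the other variables.
* The map $U\mapsto V$ commutes with gauge transformations, coarse translations and coordinate reflections. For reversal of $b$, use $\lg(\tilde U_e^{-1}W_b)=-\operatorname{Ad}(W_b^{-1})\lg Z_e$. Moreover, $V_b$ depends only on edges in $\square_y\cup\square_{y'}$.
* Each $Z_e$ is the holonomy of a short loop. So, with the maximum taken over boundedly many nearby plaquettes,
$$|1-Z_e|,\ |V_b-W_b|,\ |1-V_{p'}|\ \le\ C\max_p|1-U_p|.\tag{4}$$

Let $U^0=U$ and $U^{j+1}=V(U^j)$.

### 2.3 Exact forces

Let $\partial_e$ be the $\mathfrak g$-valued gradient for left translation of the variable on $e$. We construct random variables $\boldsymbol\Phi^j_e$, bounded by $C^{j+1}$, such that for every smooth local $f$,
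$$\hbar_j\,\mathbb E\,\partial_ef(U^j)=\mathbb E\,f(U^j)\boldsymbol\Phi^j_e .\tag{5}$$
For $j=0$, integration by parts gives this with $\boldsymbol\Phi^0_e=\partial_eS$.

Given $\boldsymbol\Phi^j$, use the coordinates $(t,Z,V)$ for $U^j$. For a fluctuation edge or coarse edge $\alpha$, let $D_\alpha$ be the gradient for left translation of $Z_\alpha$ or $V_\alpha$, with the other coordinates fixed. Then $D_\alpha=\sum_ec_{\alpha e}\partial_e$, with boundedly many bounded, smooth, local coefficients.

These vector fields preserve Haar measure. So (5) gives $\hbar_j\mathbb ED_\alpha f=\mathbb Ef\,\mathbf P_\alpha$, where $\mathbf P_\alpha=\sum_ec_{\alpha e}\boldsymbol\Phi_e^j$. Thus (5) holds at level $j+1$ with
$$\boldsymbol\Phi_b^{j+1}=3^{4-d}\,\mathbb E[\mathbf P_b\mid U^{j+1}].\tag{6}$$
For a fluctuation edge $e$, the operator $D_e$ annihilates functions of $V$. Hence, for any finite family of smooth local $\mathfrak g$-valued functions $w_e$,
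$$\mathbb E\Big[\sum_e\big(\langle\mathbf P_e,w_e\rangle-\hbar_jD_e\cdot w_e\big)\,\Big|\,U^{j+1}\Big]=0.\tag{7}$$

## 3. The linear theory

For $\ell=3^j$, define the block Maxwell operator by
$$\langle a,\Delta_ja\rangle=\ell^{4-d}\min\{\|\mathrm dA\|_2^2:Q_\ell A=a\}.$$
Let $s_\mu(\omega)=e^{i\omega_\mu}-1$, and let $\nabla$ denote a unit difference.

**Lemma 4.** The Fourier symbols $\Delta_j(\omega)$ are bounded in every $C^r$, uniformly in $j$. They satisfy
$$\Delta_j\mathrm d=0,\qquad\Delta_j\ge\mathrm d^*\mathrm d,\qquad|s|^2\le\Delta_j(\omega)+ss^*\le C|s|^2.$$
For $a=\delta_b$, the minimizing curvature $F=\mathrm dA$ satisfies, for every $r$,
$$|F(x)|\le C_r\ell^{-2}\langle x/\ell-b\rangle^{-r},\qquad|\nabla F(x)|\le C_r(1+j)^d\ell^{-3}\langle x/\ell-b\rangle^{-r}.$$

*Proof.* Write $A(x)=\ell^{-1}(2\pi)^{-d}\int_{|q|\le\pi\ell}\hat A(q)e^{iq\cdot x/\ell}dq$, and put
$$\xi_\mu(q)=\ell(e^{iq_\mu/\ell}-1),\qquad\mathcal Q(q)=\Big(\prod_\nu\frac{\sin(q_\nu/2)}{\ell\sin(q_\nu/2\ell)}\Big)\operatorname{diag}\Big(\frac{s_\mu(q)}{\xi_\mu(q)}\Big).$$
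The problem decouples over $\omega$. We must minimize $\sum_q|\xi(q)\wedge\hat A(q)|^2$ subject to $\sum_q\mathcal Q(q)\hat A(q)=\hat a(\omega)$, where $q=\omega+2\pi n$ with $n\in\mathbb Z^d$ and $|n|<\ell/2$.

Allow $|\omega|<\pi+\frac12$. Uniformly in $\ell$, the matrix $\mathcal Q(q)$ and each of its derivatives are $O(\prod_\mu\langle q_\mu\rangle^{-1})$, and $\mathcal Q(\omega)^{-1}$ is bounded. Also $|\xi(q)|\asymp|q|$, and the derivatives of $\xi$ are bounded. Define
$$\mathcal M=(\mathcal Q^{-1})^*(|\xi|^2-\xi\xi^*)\mathcal Q^{-1}\Big|_{q=\omega},\qquad\Theta=\sum_{q\ne\omega}\frac{\mathcal Q(q)\mathcal Q(q)^*}{|\xi(q)|^2}.$$
Both are nonnegative and bounded in every $C^r$. Hence $\det(1+\Theta\mathcal M)\ge1$, and $(1+\Theta\mathcal M)^{-1}$ is bounded in every $C^r$. Set
$$v=(1+\Theta\mathcal M)^{-1}\hat a,\qquad\hat A(\omega)=\mathcal Q(\omega)^{-1}v,\qquad\hat A(q)=\frac{\mathcal Q(q)^*\mathcal Mv}{|\xi(q)|^2}\quad(q\neq\omega).$$
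This satisfies the constraint. Since $\mathcal Q(q)\xi(q)$ is a multiple of $s$ and $\mathcal Ms=0$, it also satisfies the Lagrange equations $(|\xi|^2-\xi\xi^*)\hat A=\mathcal Q^*\mathcal Mv$. Therefore $\Delta_j=\mathcal M(1+\Theta\mathcal M)^{-1}$. This gives the smoothness, the identity $\Delta_js=0$, and the upper bound.

The map $\mathrm dA\mapsto\mathrm dQ_\ell A$ has a nonnegative kernel with row sums $\ell^2$ and column sums $\ell^{2-d}$. Schur's test gives $\Delta_j\ge\mathrm d^*\mathrm d$.

The minimizing curvature is unique, so the formulas for $\hat F=\xi\wedge\hat A$ agree on overlaps. For $b$ at the origin, $\hat F$ is therefore smooth and periodic, with every derivative $O(\langle q\rangle^{-1}\prod_\mu\langle q_\mu\rangle^{-1})$. This bound is integrable on $\mathbb R^d$. A difference multiplies $\hat F$ by $\xi_\mu/\ell$, and $\int_{|q|\le\pi\ell}\prod_\mu\langle q_\mu\rangle^{-1}dq\le C(1+j)^d$. Integration by parts in $q$ finishes the proof. ∎

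Put $t=1$, $Z=e^z$ and $V=e^a$ in §2.2. Then $U=e^{A(z,a)}$, where
$$A(z,a)=Bz+Ja+\text{higher-order terms}$$
is analytic and of finite range. Here $QB=0$ and $QJ=1$. The operator $J$ copies $a_b$ onto the $3^{d-1}$ edges joining the two blocks of $b$.

For $A=Bz+Ja$, the field $z$ is a finite-range linear function of $\mathrm dA$. Hence $B^T\Delta_jB\ge c>0$. By Lemma 4, the operators
$$\mathcal C_j=(B^T\Delta_jB)^{-1},\qquad H_j=J-B\,\mathcal C_jB^T\Delta_jJ$$
have kernels that decay faster than any power, uniformly in $j$.

A linear gauge transformation with zero block means puts any $A$ in the block tree gauge without changing $QA$. So $H_ja$ minimizes $\langle A,\Delta_jA\rangle$ subject to $QA=a$, and it is the only minimizer in that gauge. Consequently $H_j$ commutes with reflections, and $\Delta_{j+1}=3^{4-d}H_j^T\Delta_jH_j$. Also, $H_j\mathrm d\lambda=J\mathrm d\lambda$ is exact.

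**Lemma 5.** Let $i\le j$, $\ell=3^{j-i}$ and $a_i=H_i\cdots H_{j-1}\delta_b$. Then $\mathrm da_i$ obeys the two pointwise bounds of Lemma 4 with this $\ell$, and
$$\sum_{|e-\ell y|<\ell/2}|a_i(e)|\le C_r\ell^{d-1}\langle y-b\rangle^{-r}.$$

*Proof.* The field $a_0$ is a minimizer at scale $3^j$, and $a_i=Q^ia_0$. Averaging the bounds of Lemma 4 gives the first claim.

Let $u_i$ be the displayed sum. We have $a_i=Ja_{i+1}+Bz$, where $z$ is a finite-range linear function of $\mathrm da_i$. So $u_i\le3^{d-1}u_{i+1}+C_r\ell^{d-2}\langle y-b\rangle^{-r}$. Iterating proves the second claim. ∎

## 4. Formal perturbation theory

### 4.1 Series

A *series* is a formal sum $P=\sum_{m,n}\gamma^mP_{m,n}$, where $P_{m,n}$ is homogeneous of degree $n$ in $\mathfrak g$-valued edge variables. This term has *weight* $2m+n$ and *index* $(m,2m+n)$. An index is *earlier* than another if it is different and componentwise no larger.

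The series is *localized at $x$* if the kernels of its coefficients satisfy, for all $r$,
$$\|P_{m,n}\|_r=\sum_{e_1,\dots,e_n}|P_{m,n}(e_1,\dots,e_n)|\Big(1+\sum_i|e_i-x|\Big)^r<\infty .$$
A family depending on $j$ is *tame* if each of these norms is at most $\operatorname{poly}(j)$, uniformly in the base point.

We use the following operations:

* sums and products;
* substitution of finite-range analytic maps vanishing at $0$, of rapidly decaying linear maps, or of $\operatorname{ax}_x$, whose coefficients at $e$ have range and size polynomial in $|e-x|$;
* taking a gradient, whose edge label is treated as one more kernel argument;
* applying a rapidly decaying kernel to that label, or contracting it with another argument or with a family localized at that edge.

By the triangle inequality, each norm of each output coefficient is bounded by a polynomial in finitely many input norms. In particular, these operations are continuous and preserve tameness.

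### 4.2 The algorithm

Let $\Phi^0_e$ and $O^0$ be the Taylor series of $\partial_eS$ and $O$. Suppose that $\Phi^j_e$ is localized at $e$ and equals $(\Delta_jA)_e$ plus terms of weight at least $2$. At level $j$, the symbol $\gamma$ stands for $\gamma_j$. Following §2.3, define
$$P_\alpha=\sum_ec_{\alpha e}\Phi^j_e(A(z,a)),\qquad\delta w=\sum_e\big(\langle P_e,w_e\rangle-\hbar_jD_e\cdot w_e\big).$$

Put $\zeta=z+\mathcal C_jB^T\Delta_jJa$, so that $Bz+Ja=B\zeta+H_ja$. For fluctuation edges, the weight-one part of $P_e$ is $(\mathcal C_j^{-1}\zeta)_e$. Write $\delta=\delta_0+\delta_1$ with $\delta_0w=\langle\mathcal C_j^{-1}\zeta,w\rangle$. For a series $f(\zeta,a)$, put
$$\Pi f=f(0,a),\qquad hf=\mathcal C_j\int_0^1(\nabla_\zeta f)(t\zeta,a)\,dt .$$
Then $\delta_0h=1-\Pi$. Every term of $\delta_1h$ strictly raises the index, so the Neumann series for $(1+\delta_1h)^{-1}$ is finite in each coefficient. With $\mathcal I=\Pi(1+\delta_1h)^{-1}$ we obtain
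$$f-\mathcal If=\delta w,\qquad w=h(1+\delta_1h)^{-1}f.\tag{8}$$

Define
$$\Phi_b^{j+1}=3^{4-d}\,\mathcal IP_b,\qquad O^{j+1}=\mathcal I\big(O^j(A(z,a))\big),$$
rewritten using $\gamma_j=\kappa\gamma_{j+1}$. These series are localized and respect constant conjugations, and $\Phi^{j+1}$ is translation covariant. Its weight-one part is $3^{4-d}J^T\Delta_jH_j=\Delta_{j+1}$, so the construction iterates.

For $(m,n)\ne(0,1)$ the recursion is triangular:
$$\Phi^{j+1}_{b;m,n}(a)=\kappa^m3^{4-d}\sum_eH_j(e,b)\,\Phi^j_{e;m,n}(H_ja)+[\text{earlier coefficients of }\Phi^j].\tag{9}$$
To see this, note that a coefficient of index $(m,u)$ enters $P_b$ at indices at least $(m,u)$. Inside $\delta_1h$ it raises the index by at least $(m,u-1)$, and $P_b$ starts at index $(0,1)$. So it reaches its own index in only two ways. Through $\Pi P_b$ it comes with the operator $J^T$. Through $-\Pi\delta_1h$ acting on the weight-one part of $P_b$, it comes with $-(B\mathcal C_jB^T\Delta_jJ)^T$. These add up to $H_j^T$.

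Similarly, since $h$ annihilates constants,
$$O^{j+1}_{m,n}(a)=\kappa^mO^j_{m,n}(H_ja)+[\text{linear in earlier coefficients of }O^j\text{ of positive degree}].\tag{10}$$
The bracket in (10) also involves finitely many coefficients of $\Phi^j$.

### 4.3 Tori and symmetries

The algorithm can be run on a twisted or untwisted torus of side $L=3^{l+1}$, for $j\le l$. Call the results $\tilde\Phi^j$ and $\tilde O^j$. They are the expansions, in $\gamma_j$ and $\log U^j$, of the exact force and of $\mathbb E[O\mid U^j]$ on that torus.

Indeed, condition on $U^j$ near $1$ and set all variables $t$ to $1$ by gauge invariance. What remains is a finite-dimensional integral over the variables $Z$ of levels below $j$. When $U^j=1$, the action vanishes only when all $Z=1$, by (4). The linearization of (4) shows that this minimum is nondegenerate.

Laplace's method with parameters therefore gives smooth asymptotic expansions for the density of $U^j$ and for conditional expectations. Conditional expectation does not lower the weight. Applying (7) to truncations of the vector field in (8) then shows, inductively in $j$, that conditional expectation acts on expansions as $\mathcal I$.

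For a localized series $P$, let $P^\circ$ be its restriction to torus fields. On the torus we use the norms with $r=0$, in which the operations of §4.2 are bounded uniformly in $L$. A vector field is restricted by summing its components over periodic images.

Restriction commutes with all these operations except the divergence. There the torus has extra terms, in which $w_e$ is differentiated in a different periodic image of $z_e$. Coefficient by coefficient, and for every $r$, these terms have norm at most
$$C_r(3^j/L)^r\|w\|_r.\tag{11}$$
So for fixed $j$, the coefficients of $\tilde\Phi^j-(\Phi^j)^\circ$ and $\tilde O^j-(O^j)^\circ$ tend to $0$ as $L\to\infty$.

**Lemma 6.** We have $\Phi_e^j=\Phi_e^j\circ\operatorname{ax}_e$ and $O^j=O^j\circ\operatorname{ax}_0$. The series $\Phi_e^j$ has no terms of degree $0$, and it is invariant under coordinate reflections that fix $e$ pointwise.

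*Proof.* On the untwisted torus, the law of $U^j$ is gauge and reflection invariant. So the exact force is covariant under both symmetries, and $\mathbb E[O\mid U^j]$ is gauge invariant. At $U^j=1$ the force vanishes, because the reflection reversing $e$ changes its sign.

Writing gauge transformations as $e^\lambda$, these statements give identities between Taylor coefficients in $(\gamma,A,\lambda)$. The identities pass to the limit $L\to\infty$. Finally, substitute the logarithm of the comb holonomy for $\lambda$. ∎

### 4.4 Power counting

Let $n_0=2$ if $G$ is semisimple and $n_0=1$ otherwise. In the semisimple case $O^j$ has no terms of degree $1$, by conjugation invariance.

**Proposition 7.** The family $\Phi^j$ is tame. So is $9^{n_0j}O^j_{m,n}$ for each $m$ and each $n\ge1$.

*Proof.* We use induction on the index. Lemma 4 covers $\Phi_{0,1}^j$.

Put $\Psi^j_e=\Phi^j_{e;m,n}\circ\pi_e$, which is invariant under $A\mapsto A+\mathrm d\lambda$. By Lemma 6, $\Phi^j_{e;m,n}-\Psi^j_e$ is built from earlier coefficients, so it is tame. Since $H_j$ preserves exact forms, (9) gives
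$$\Psi^{j+1}=\kappa^m\mathcal L_j\Psi^j+\Sigma^j,\qquad(\mathcal L_j\Psi)_b(a)=3^{4-d}\sum_eH_j(e,b)\Psi_e(H_ja).$$
The source $\Sigma^j$ is tame and has the same gauge and reflection invariances as $\Psi^j$.

Let $\Sigma$ be any degree-$n$ family with these invariances. Put $\ell=3^{j-i}$ and $\mathbf H=H_i\cdots H_{j-1}$. Then
$$(\mathcal L_{j-1}\cdots\mathcal L_i\Sigma)_b(a)=\ell^{4-d}\sum_e\mathbf H(e,b)\,\Sigma_e(\mathbf Ha).\tag{12}$$
Since $\Sigma_e=\Sigma_e\circ\pi_e$, it is a polynomial in $\mathrm dA$ with a rapidly decaying kernel. By Lemma 5, each of its $n$ arguments contributes $\ell^{-2}$, and the sum over $e$ contributes $\ell^{d-1}$. All factors decay rapidly on scale $\ell$. So the $r$-norm of (12) is at most $C\ell^{3-2n}\|\Sigma\|_{r'}$ for some $r'$. This is bounded in $\ell$ when $n\ge2$.

When $n=1$, $\Sigma_e$ vanishes on fields of constant curvature. This is because each component $F_{\mu\nu}$ changes sign under some reflection that fixes $e$ pointwise. We may therefore subtract from $\mathrm d\mathbf Ha$ its value at $e$ and use the gradient bound of Lemma 5. This gains a factor $(1+j)^d/\ell$.

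In all cases (12) has norm at most $C(1+j)^d\|\Sigma\|_{r'}$. Summing over the $j$ sources and the initial term shows that $\Psi^j$ is tame.

For observables, apply the same argument to $O^j_{m,n}\circ\pi_0$, using (10). By induction, the source at step $i$ has norms at most $\operatorname{poly}(i)9^{-n_0i}$. Substituting $\mathbf H$ costs $C\ell^{-2n}\le C\ell^{-2n_0}$. Sum over $i$. ∎

For $m\ge1$, equation (10) now gives
$$\kappa^{-mj}O^j_{m,0}=\sum_{i<j}\kappa^{-m(i+1)}c_{i,m},\qquad|c_{i,m}|\le\operatorname{poly}(i)\,9^{-n_0i}.\tag{13}$$
Define $a_m(O)$ as the limit of (13) as $j\to\infty$, and $a_0(O)$ as the value of $O$ at $U=1$. The limit exists for all $m$ if $d\ge4$. It exists for $m\le3$ if $d=3$ and $n_0=2$.

### 4.5 Proof of Theorem 2

Let $L=3^{l+1}$. We claim that for all $r$ and $j\le l$, each coefficient of $\tilde\Phi^j-(\Phi^j)^\circ$ has norm at most $\operatorname{poly}(l)(3^j/L)^r$.

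Assume this for earlier indices. By (9), (11) and Proposition 7, the norm $u_j$ in question satisfies $u_0=0$ and
$$u_{j+1}\le Cu_j+\operatorname{poly}(l)(3^j/L)^r,$$
with $C$ independent of $r$. Taking $3^r>2C$ proves the claim. The same argument with (10) bounds the coefficients of $\tilde O^j-(O^j)^\circ$ by $\operatorname{poly}(l)81^{-j}(3^j/L)^r$.

Any tuple in $SU(N)$ with the commutation relations of the $\Gamma_\mu$ is conjugate to $(\Gamma_\mu)$ up to central factors, by the finite Stone–von Neumann theorem. So the flat configurations form finitely many gauge orbits, related by central symmetries that preserve $S$ and $O$. It suffices to expand around the orbit of $1$.

The commuting maps $\operatorname{Ad}\Gamma_\mu$ have no common nonzero fixed vector in $\mathfrak g$. Hence no allowed momentum is zero, and every closed twisted $1$-form is exact. On the final torus, of side $3$, the Hessian $\Delta_l\ge\mathrm d^*\mathrm d$ is therefore uniformly positive on a fixed slice transversal to the gauge orbit.

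Apply Laplace's method on this slice, whose dimension and Jacobian do not depend on $l$. The coefficients of $\tilde\Phi^l$ are at most $\operatorname{poly}(l)$, and the positive-degree coefficients of $\tilde O^l$ are at most $\operatorname{poly}(l)81^{-l}$. Thus
$$a_m^{(L)}=\kappa^{-ml}\big(O^l_{m,0}+O(\operatorname{poly}(l)81^{-l})\big).$$
Comparison with (13) finishes the proof. ∎

## 5. The series approximate the exact forces

We return to $\mathbb P\in\mathcal G_\beta$. Fix $k>0$, with $k<1$ if $d=3$. Put $\theta=1-k$ if $d=3$ and $\theta=1$ otherwise, and set
$$j_*=\lfloor k\log_3\beta\rfloor,\qquad\rho=\beta^{-\theta/3},\qquad R=\beta^{\theta/30},\qquad\eta_j=\beta^{\theta/10}\sqrt{\hbar_j}.$$
For $j\le j_*$ we have $\beta^{-1-kd}\le\hbar_j\le\gamma_j\le\beta^{-\theta}$ and $\eta_j\le\rho$.

All estimates below are for large $\beta$, and are uniform in $\mathbb P$, $j$ and position. A quantity is *negligible* if it is $O(\beta^{-M})$ for every $M$. For $\bar\jmath=\bar\jmath(\beta)\le j_*$, consider the hypothesis
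$$\mathrm H(\bar\jmath):\qquad\mathbb P(|1-U_p^j|>\eta_j)\text{ is negligible for }j\le\bar\jmath .$$
By (3), $\mathrm H(0)$ holds.

Let $[P]$ be the part of a series $P$ that has weight at most $K$ and involves only edges within distance $R$ of its base point. Define
$$\hat\Phi^j_e=[\Phi^j_e](\lg\operatorname{ax}_eU^j),\qquad\hat O^j=[O^j](\lg\operatorname{ax}_0U^j).$$
These are smooth local functions bounded by $\operatorname{poly}(j)$. The first is exactly gauge covariant, and the second is exactly gauge invariant.

**Proposition 8.** Assume $\mathrm H(\bar\jmath)$. For every $M$, all sufficiently large $K$, and all $j\le\bar\jmath$,
$$\mathbb E|\boldsymbol\Phi_e^j-\hat\Phi_e^j|+|\mathbb EO-\mathbb E\hat O^j|=O(\beta^{-M}).$$

*Proof.* Let $\epsilon_j=\sup_e\mathbb E|\boldsymbol\Phi_e^j-\hat\Phi_e^j|$. Taylor's theorem gives $\epsilon_0\le\rho^{K/2}$ and $\mathbb E|O-\hat O^0|\le\rho^{K/2}$.

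Fix $j<\bar\jmath$ and a coarse edge $b$, which we may place at the origin. Let $\Omega$ be the event that $|1-U^j_p|\le\rho$ for all plaquettes within distance $CR$. Its complement has negligible probability. Every variable below is bounded by a power of $\beta$, so the complement contributes negligibly.

Put $U^j$ in the block tree gauge, and then put $V=U^{j+1}$ in axial gauge at $0$. Let $z=\lg Z$ and $a=\lg V$ in this gauge. By (1) and (4), all relevant variables satisfy $|z|,|a|\le CR\rho$ on $\Omega$.

Take $w$ from (8), with $f$ a component of $P_b$, and let $\hat w=[w](z,a)$. The second gauge transformation depends only on $V$, so it commutes with variation of $Z$. Hence (7) applies to $\hat w$, with $\mathbf P_e$ and $D_e$ rotated into this gauge.

Define $\hat P_\alpha$ and $\hat\delta$ by using $\hat\Phi^j$ in place of $\boldsymbol\Phi^j$. By (6) and (7), componentwise,
$$3^{d-4}(\boldsymbol\Phi_b^{j+1}-\hat\Phi_b^{j+1})=\mathbb E\Big[\mathbf P_b-\hat P_b-\sum_e\langle\mathbf P_e-\hat P_e,\hat w_e\rangle+X\,\Big|\,V\Big],\tag{14}$$
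where $X=\hat P_b-\hat\delta\hat w-[\mathcal IP_b]$.

By covariance, $X$ is an explicit function of $(z,a,\gamma_j)$. On $\Omega$, replace these arguments by $(uz,ua,u^2\gamma_j)$, for complex $|u|\le\rho^{-1/2}$. Each axial variable occurring in $X$ is the logarithm of a product of at most $CR$ exponentials. Their exponents have total size at most $CR^2\rho^{1/2}=o(1)$. So $X$ is analytic on this disc and bounded there by $\operatorname{poly}(j)$.

Without the spatial truncations, its Taylor coefficients in $u$ through order $K$ would vanish, by (8) and Lemma 6. By tameness, those truncations change each kernel norm by at most $\operatorname{poly}(j)R^{-r}$, for every $r$. So these Taylor coefficients are negligible. Cauchy's estimate for the remainder gives, on $\Omega$,
$$|X|\le\operatorname{poly}(j)\rho^{(K+1)/2}+\text{negligible}.$$

The weight-zero part of $w$ is $\mathcal C_jB^T\Delta_jJ\delta_b$, whose $\ell^1$ norm is uniformly bounded. The other terms contribute at most $\operatorname{poly}(j)R\rho=o(1)$ on $\Omega$. Thus $\sum_e\sup_\Omega|\hat w_e|\le C$. Taking $L^1$ norms in (14) gives
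$$\epsilon_{j+1}\le C\epsilon_j+\rho^{K/2}.$$
Here $C$ does not depend on $j$ or $K$; only the threshold for $\beta$ depends on $K$. Since $j\le k\log_3\beta$, we get $\epsilon_j\le\beta^{C'}\rho^{K/2}$ with $C'$ independent of $K$. This proves the bound on the forces.

For the observable, take $w$ from (8) with $f=O^j(A(z,a))$, and put $X=\hat O^j-\hat\delta\hat w-\hat O^{j+1}$. The same estimates give
$$|\mathbb E\hat O^j-\mathbb E\hat O^{j+1}|\le\operatorname{poly}(j)\epsilon_j+\rho^{K/2}.$$
Sum over $j$. ∎

## 6. Reflection positivity keeps the block fields small

**Proposition 9.** $\mathrm H(j_*)$ holds. Moreover, $\|1-U^j_p\|_{L^q}\le C_q\sqrt{\hbar_j}$ for all $j\le j_*$ and $q<\infty$.

*Proof.* Assume $\mathrm H(\bar\jmath)$, fix $j\le\bar\jmath$, and write $\hbar=\hbar_j$. We first prove the moment bound at level $j$.

Let $A=\lg\operatorname{ax}_0U^j$ on edges with $|e|\le3R$, and let $A=0$ elsewhere. Put $F=\mathrm dA$ and $Y=\Delta_jA$, and let $g$ be the comb holonomy from $0$. Let $\Omega$ be the event that $|1-U^i_p|\le\eta_i$ for all $i\le j$ and $|p|\le4R\,3^{j-i}$. Its complement has negligible probability.

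On $\Omega$ we have $|A|\le CR\eta_j$ by (1). Since $\Phi^j$ is tame and has no constant terms, for $|p|,|e|\le R$ we get
$$F_p=\operatorname{Ad}(g_p)\lg U_p^j+o(\sqrt\hbar),\qquad Y_e=\operatorname{Ad}(g_e)\hat\Phi^j_e+o(\sqrt\hbar).\tag{15}$$
Indeed, apart from negligible tails, the errors are at most
$$\operatorname{poly}(j)\big(R^4\eta_j^2+\gamma_jR\eta_j\big)\le\operatorname{poly}(j)\,\beta^{-\theta/6}\sqrt\hbar .$$
Hence (15) also holds in every $L^q$.

*Step 1: the force is small.* Let $f$ be a component of $\hat\Phi_e^j$. Each axial variable comes from a loop that passes through $e$ at most twice. So $|\partial_ef|\le C$ on $\Omega$, and $|\partial_ef|\le\operatorname{poly}(j)$ everywhere. For even $q$, apply (5) to $f^{q-1}$ and use Proposition 8 with $K$ large:
$$\mathbb Ef^q\le C_q\hbar\,\mathbb Ef^{q-2}+\hbar^{q/2}.$$
Hölder's inequality and (15) give $\|Y_e\|_{L^q}\le C_q\sqrt\hbar$ for $|e|\le R$.

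*Step 2: the curvature varies slowly.* For $\omega\ne0$, Lemma 4 gives $\hat F=T\hat Y$, where $T=s\wedge(\Delta_j+ss^*)^{-1}$. Let $\chi$ be a smooth bump supported in the unit ball and equal to $1$ near $0$. For a constant $\Lambda\ge1$,
$$F=\chi_\Lambda*F+T_\Lambda*Y,\tag{16}$$
where the kernels have symbols $\chi(\Lambda\omega)$ and $(1-\chi(\Lambda\omega))T(\omega)$. Both decay rapidly, uniformly in $j$, and $\|\nabla\chi_\Lambda\|_{\ell^1}\le C/\Lambda$.

Put $\mathsf M=\hbar^{-1/2}\sup_p\|\lg U_p^j\|_{L^q}$, which is finite. Terms of (16) beyond distance $R$ are negligible. Therefore
$$\hbar^{-1/2}\|F_{\mu\nu}(\hat\mu)-F_{\mu\nu}(-2\hat\mu)\|_{L^q}\le C\mathsf M/\Lambda+C_{q,\Lambda}.\tag{17}$$

*Step 3: slow variation forces smallness.* The block link $U^j(0,\hat\mu)$ depends on both sides of the plane $x_\mu=0$, so we replace it by a one-sided transporter. Define
$$\mathsf T_0=U^0(0,\hat\mu),\qquad\mathsf T_{i+1}=\mathsf T_i\,U^i(\hat\mu,2\hat\mu)\,U^i(2\hat\mu,3\hat\mu).$$
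Then $\mathsf T_j$ depends only on original edges in $\{x_\mu\ge0\}$. By (4) and induction, $|\mathsf T_j-U^j(0,\hat\mu)|\le Cj\rho$ on $\Omega$.

Let $p$ be the $(\mu,\nu)$-plaquette at $\hat\mu$, and let $v\in\mathfrak g$ be a unit vector. The variable $\Xi=\langle v,\operatorname{Ad}(\mathsf T_j)\lg U_p^j\rangle$ also depends only on that half-space. Reflection reverses the orientation of $p$. So, with $\Xi'=\sigma\Xi$, we have in every $L^q$
$$\Xi=\langle v,F_{\mu\nu}(\hat\mu)\rangle+o(\sqrt\hbar),\qquad\Xi'=-\langle v,F_{\mu\nu}(-2\hat\mu)\rangle+o(\sqrt\hbar).\tag{18}$$

Take $q=2r$ with $r$ odd. By (2), $\mathbb E\,\Xi^r\Xi'^r\ge0$. Hence
$$2\,\mathbb E\,\Xi^{2r}\le\mathbb E(\Xi^r+\Xi'^r)^2\le r^2\,\mathbb E\big[(\Xi+\Xi')^2\max(|\Xi|,|\Xi'|)^{2r-2}\big].$$
Hölder's inequality gives $\|\Xi\|_{L^q}\le r\|\Xi+\Xi'\|_{L^q}$. Sum over an orthonormal basis of vectors $v$, and use (17), (18) and translation invariance. This yields
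$$\mathsf M\le C_q\mathsf M/\Lambda+C_{q,\Lambda}.$$
Choosing $\Lambda=2C_q$ proves the moment bound.

*Step 4: extending the range.* By Markov's inequality, $\mathbb P(|1-U_p^{\bar\jmath}|>\beta^{\theta/20}\sqrt{\hbar_{\bar\jmath}})$ is negligible. By (4), one blocking step multiplies the local maximum of $|1-U^j_p|/\sqrt{\hbar_j}$ by at most a constant $C_1$.

Choose $c>0$ with $C_1^{c\log\beta}\le\beta^{\theta/20}$. A union bound over polynomially many plaquettes gives $\mathrm H(\min(\bar\jmath+\lfloor c\log\beta\rfloor,j_*))$. Starting from $\mathrm H(0)$, we reach $j_*$ after a number of rounds that does not depend on $\beta$. ∎

## 7. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** Take $j=j_*$, so that $3^j\asymp\beta^k$. By Propositions 8 and 9, we may replace $\mathbb EO$ by $\mathbb E\hat O^j$, up to any prescribed power of $1/\beta$. By (1) and Propositions 7 and 9, the terms of positive degree contribute at most
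$$\operatorname{poly}(j)\,9^{-n_0j}\hbar_j^{n_0/2}.\tag{19}$$
The constant terms are $\sum_{m\le K/2}\beta^{-m}\kappa^{-mj}O^j_{m,0}$.

If $d\ge4$, then (13) gives $O^j_{m,0}=a_m+O(\operatorname{poly}(j)9^{-j})$. Taking $k=M+1$ proves (a).

If $d=3$ and $n_0=2$, then (19) is at most $\operatorname{poly}(j)\beta^{-1-3k}$. For $1\le m\le3$, the tail of (13) contributes at most $\operatorname{poly}(j)81^{-j}\gamma_j^m$, which obeys the same bound. For $m\ge4$, the whole term is at most
$$\operatorname{poly}(j)\sum_{i<j}81^{-i}\gamma_{i+1}^4\le\operatorname{poly}(j)\beta^{-4}.$$
Taking $k$ close to $1$ proves (b). ∎

**Lemma 10.** Take any sequence $\beta\to\infty$, with $\mathbb P\in\mathcal G_\beta$ and $j\le j_*$. Along a subsequence, $\Delta_j\to\Delta$, and the finite-dimensional distributions and moments of $F/\sqrt{\hbar_j}$ converge. The limit is a centered Gaussian field whose $\dim G$ components are independent, each with spectral density
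$$(s\wedge)(\Delta+ss^*)^{-1}(s\wedge)^*.\tag{20}$$

*Proof.* By Lemma 4 and §6, we can choose a subsequence along which $\Delta_j\to\Delta$ in every $C^r$ and $(F,Y)/\sqrt{\hbar_j}\to(\mathsf F,\mathsf Y)$. The moments of the limit are bounded uniformly in position.

For $v\in\mathfrak g$, consider the vector field $\langle\operatorname{Ad}(g_e)^{-1}v,\partial_e\rangle$. It generates a left or right translation of $U^j_e$ by an element depending only on other edges, so it preserves Haar measure. On $\Omega$, within radius $3R$, the derivative of $A$ along it is $v\delta_e-\mathrm d\lambda+o(1)$, with $\lambda$ bounded. So the derivative of $Y_{e'}$ is $\Delta_j(e',e)v+o(1)$.

By (5), (15) and Proposition 8, every trigonometric polynomial $\varphi$ satisfies
$$\mathbb E\,\mathsf Y_e\,\varphi(\mathsf Y)=\sum_{e'}\Delta(e',e)\,\mathbb E\,\frac{\partial\varphi}{\partial\mathsf Y_{e'}}(\mathsf Y).$$
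Thus $\mathsf Y$ is centered Gaussian with covariance $\Delta$.

Identity (16) passes to the limit. The density $T\Delta T^*$ equals (20) and is bounded. So, as $\Lambda\to\infty$, $T_\Lambda*\mathsf Y$ converges in $L^2$ to a Gaussian field $\mathsf G$ with that density. Since $\|\nabla\chi_\Lambda\|_{\ell^1}\to0$, the difference $\mathsf Z=\mathsf F-\mathsf G$ is constant in space.

Extend the transporter $\mathsf T_j$ along the $\mu$-axis by level-$j$ links. As in (18), inequality (2) gives
$$\mathbb E\langle\mathsf F_{\mu\nu}(t\hat\mu),\mathsf F_{\mu\nu}(-(t+1)\hat\mu)\rangle\le0\qquad(t\ge1).$$
By the Riemann–Lebesgue lemma, the covariances of $\mathsf G$ decay, and $\mathsf G(x)\to0$ weakly in $L^2$ as $|x|\to\infty$. So the left side tends to $\mathbb E|\mathsf Z_{\mu\nu}|^2$, which forces $\mathsf Z=0$. ∎

**Proof of Theorem 3.** For a centered observable $f$ supported in $\{x_\mu\ge0\}$, put $c_f(t)=\mathbb E[\tau_{t\hat\mu}f\cdot\sigma\tau_{t\hat\mu}f]$. By (2) and Cauchy–Schwarz, $c_f$ is nonnegative and log-convex. Hence $c_f(t)\le e^{-2t\operatorname{gap}(\mathbb P)}\operatorname{Var}f$.

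Apply Cauchy–Schwarz once more. If the supports of two observables are separated by a slab of width $2t$, their correlation coefficient is at most $e^{-2t\operatorname{gap}(\mathbb P)}$.

Take $j=j_*$ and $\ell=3^j$. Suppose that $\ell\operatorname{gap}(\mathbb P)\to\infty$ along some sequence, and apply Lemma 10. Let $c(x)$ be the limiting covariance of one component of $F_{12}/\sqrt{\hbar_j}$.

By Lemma 4, its spectral density is comparable to $(|s_1|^2+|s_2|^2)/|s|^2$. Since $d\ge3$, this density has no continuous extension to $0$. So $c$ is not finitely supported, and $c(x)\ne0$ for some $|x|\ge6$.

Let $f=|1-U^j_p|^2/\hbar_j$, where $p$ is the $(1,2)$-plaquette at $0$. This is an observable supported within distance $2\ell$ of the origin. The correlation coefficient of $f$ and $\tau_{\ell x}f$ tends to $(c(x)/c(0))^2>0$. But it is at most $e^{-2\ell\operatorname{gap}(\mathbb P)}\to0$, a contradiction. ∎

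Finally, we extend the theorem of [C1] to all orders and all compact Lie groups.

**Corollary 11.** For $d\ge4$, the infinite-volume free energy per site has an asymptotic expansion
$$\mathcal F(\beta)\sim-\tfrac12(d-1)\dim G\,\log\beta+\sum_{m\ge0}\mathcal F_m\beta^{-m}.$$

*Proof.* Let $O=\frac12\sum_p|1-U_p|^2$, summed over the plaquettes at the origin. The function $\mathcal F$ is convex, and $\mathcal F'=-\mathbb EO$ almost everywhere. For $j=0$, the matrix (20) is a projection of rank $d-1$, so $a_1(O)=\frac12(d-1)\dim G$. Integrate the expansion of Theorem 1. ∎

For $G=U(N)$, the constant $\mathcal F_0$ is the one computed in [C1].
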